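\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\nrm}[1]{\|#1\|}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\con}{\subseteq}
\newcommand{\rest}{\upharpoonright}

\begin{document}

\title[Non-separable $L_1$-preduals and Choquet simplices]{A Choquet simplex that is not a trace simplex, and an $L_1$-predual that is not a quotient of a $C(K)$-space}
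\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a Choquet simplex of weight $\aleph_2$ that is not the tracial state space of any C*-algebra, and an $L_1$-predual of density $\aleph_1$ that is not isomorphic to a quotient of any $C(K)$-space. Thus the realization theorems of K. R. Goodearl and B. Blackadar and the quotient theorem of W. B. Johnson and M. Zippin fail in the non-separable setting. Both cardinals are the least possible.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether all Choquet simplices, and all $L_1$-preduals, can be obtained from algebras. Recall that a Banach space is an \emph{$L_1$-predual} when its dual is isometric to some $L_1(\mu)$. The basic examples are the spaces $C(L)$ with $L$ compact and, more generally, the \emph{simplex spaces} $\Aff(S)$ of continuous affine functions on a Choquet simplex $S$.

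In the separable case there are two groups of classical answers. The first concerns simplices. The tracial states of a unital C*-algebra, the pseudo-rank functions of a von Neumann regular ring and the invariant probability measures of a homeomorphism of a compact space all form Choquet simplices. By theorems of K. R. Goodearl \cite{Go1}, B. Blackadar \cite{Bl} and T. Downarowicz \cite{Dow}, every metrizable simplex arises in each of these three ways. The second group concerns Banach spaces. Every separable $L_1$-predual is a quotient of the space of continuous functions on the Cantor set (W. B. Johnson and M. Zippin \cite{JZ}) and is complemented in a simplex space (A. J. Lazar and J. Lindenstrauss \cite{LL}). With complex scalars, it is also complemented in a C*-algebra (W. Lusky \cite{Lu}).

As far as we know, it has remained open whether every Choquet simplex is a trace simplex, and whether every $L_1$-predual is a quotient of a $C(L)$-space. There are $L_1$-preduals, even $M$-spaces, that are not \emph{complemented} in any $C(L)$ \cite{BL,Be}. Since such spaces can be separable, this is not an obstruction to being a quotient. On the algebraic side, the argument of Goodearl and D. Handelman \cite{GH} realizes the simplices of weight $\aleph_1$. The closest negative results are due to F. Wehrung. He found dimension groups of size $\aleph_2$ that are not the $K_0$-group of a regular ring \cite{We1}, and larger ones whose positive cone does not come from a C*-algebra of real rank zero \cite{We2}. These examples leave the question for simplices open, because one simplex is the state space of many groups, and a C*-algebra may have no non-trivial projections.

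We answer both questions in the negative. Theorem \ref{thm:simplex} gives a Choquet simplex $K$ of weight $\aleph_2$ such that no operator from a C*-algebra into $\Aff(K)$ has dense range. It follows that $K$ is not a simplex of traces, of KMS states or of invariant measures. It is not a simplex of pseudo-rank functions either. Theorem \ref{thm:predual} gives an $L_1$-predual of density $\aleph_1$ that is not a quotient of any simplex space, and in particular of any $C(L)$.

The construction follows the idea by which J. Lopez-Abad \cite{LA} extended the Bourgain--Pisier embedding theorem \cite{BP} to arbitrary densities. One replaces a sequence of extensions by a system $(E_s)$ indexed by the finite subsets of a cardinal. The spaces attached to the proper subsets of $s$ are amalgamated by push-outs, and a copy of some $\ell_\infty^n$ is then added. In \cite{LA} this carries a separable theorem over to the limit. We use the same scheme, with isometries in place of the $\eta$-admissible diagrams, to show that separable theorems do not carry over. The feature we exploit is that push-outs impose no unnecessary relations. As a result, functionals prescribed on different spaces $E_s$ can be glued, with no increase of the norm, as soon as they agree on the overlaps.

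Measures on a product space cannot be glued in this way, as N. N. Vorob'ev observed \cite{Vo}, and the same phenomenon underlies the Bell inequalities. Suppose that our space is the image of an algebra. We lift its generators, multiply the liftings and map the products back. Each product lies close to some $E_s$, and a free set theorem provides many generators for which these sets $s$ overlap very little. A glued functional then violates an inequality that holds in the algebra. The use of free sets against a freely generated object is borrowed from Wehrung \cite{We1}. We do not know whether every $L_1$-predual of density $\aleph_1$ is a quotient of a non-commutative C*-algebra.

Section 2 collects the facts that we need on simplices, push-outs and free sets, and treats the simplices of weight $\aleph_1$. Section 3 contains the main theorems and their proofs.

\section{Background and basic facts}

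Banach spaces are real, and an \emph{operator} is a bounded real-linear map. C*-algebras are complex, and are regarded as real spaces when they are the domain of an operator. We use the following standard facts about a compact convex set $S$ and about $L_1$-preduals (see \cite{Al,La}, and \cite{DV} for (S3)).
\begin{enumerate}
\item[(S1)] $S$ is a Choquet simplex if and only if $\Aff(S)$ has the Riesz decomposition property. The weight of an infinite $S$ is the density of $\Aff(S)$.
\item[(S2)] A linear subspace of $\Aff(S)$ that contains the constants and separates the points of $S$ is dense.
\item[(S3)] A projective limit of Choquet simplices is a Choquet simplex.
\item[(S4)] The closure of a directed union of isometric copies of spaces $\ell_\infty^n$ is an $L_1$-predual.
\end{enumerate}
Every $C(L)$ is a simplex space, and every $M$-space is a hyperplane of a simplex space.

The push-out of two isometric embeddings $j_i:E_0\to E_i$, $i=1,2$, is
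$$(E_1\oplus_1E_2)/\{(j_1e,-j_2e):e\in E_0\}.$$
Its dual ball consists of the pairs in $B_{E_1^*}\times B_{E_2^*}$ that agree on $E_0$. In the same way, the dual ball of the push-out of a finite system of spaces consists of the compatible families of functionals. If the spaces are finite dimensional and polyhedral, this ball is a polytope, and the push-out embeds isometrically into $\ell_\infty(V)$, where $V$ is the set of vertices. We shall work with this dual description.

The next consequence of the polar decomposition allows us to treat an arbitrary functional as if it were positive.

\begin{lemma}\label{lem:polar}
Let $\Phi$ be a real-linear functional of norm at most $1$ on a C*-algebra $\mathcal A$, and let $\eps>0$. There is $h\in\mathcal A$ with $\nrm h\le1$ such that
$$\Phi(b)^2\le\Phi(hb^*b)+\eps\qquad\text{whenever }\nrm b\le1.$$
\end{lemma}

\begin{proof}
Write $\Phi=\operatorname{Re}\Psi$ with $\Psi$ complex-linear and $\nrm\Psi\le1$. By the polar decomposition \cite[Section III.4]{Ta}, there are a positive functional $\psi$ with $\nrm\psi\le 1$ and a partial isometry $v\in\mathcal A^{**}$ such that $\Psi=\psi(v\,\cdot)$ and $\psi=\Psi(v^*\,\cdot)$. The Cauchy--Schwarz inequality gives $|\Psi(b)|^2\le\psi(b^*b)$. By Goldstine's theorem and the separate weak* continuity of the product of $\mathcal A^{**}$, the functional $\psi$ is in the weak closure of the convex set $\{\Psi(h\,\cdot):h\in\mathcal A,\ \nrm h\le1\}$. Hence it is in its norm closure, and we choose $h$ with $\nrm{\Psi(h\,\cdot)-\psi}\le\eps$.
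\end{proof}

\subsection{Free sets}
The case $k=1$ of the following lemma is classical, and the case $k=2$ is due to A. Hajnal and A. M\'at\'e \cite{HM}. We include the short proofs.

\begin{lemma}\label{lem:free}
Let $k\in\{1,2\}$, let $|I|\ge\aleph_k$, and let a finite set $s(e)$ be given for each $e\in[I]^k$. For every $N$ there is $F\con I$ with $|F|=N$ such that $s(e)\cap F\con e$ for all $e\in[F]^k$.
\end{lemma}

\begin{proof}
Let $k=1$. For some $d$ there are infinitely many $\al$ with $|s(\{\al\})|\le d$. Take $(2d+1)N$ of them, and join two of them if one belongs to the set of the other. Every non-empty subgraph has a vertex of degree at most $2d$. We pick such a vertex, delete it together with its neighbours, and repeat this $N$ times.

Let $k=2$. Choose successively disjoint sets $J_1,\dots,J_N\con I$ of size $\aleph_1$ such that $J_l$ misses $s(e)$ for every pair $e\con\bigcup_{i<l}J_i$. We select $\al_l\in J_l$ for $l=N,N-1,\dots,1$, shrinking the sets $J_i$, $i<l$, to uncountable subsets at each step.

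Suppose that $\al_{l+1},\dots,\al_N$ have been selected. For $\be\in\bigcup_{i<l}J_i$ let $s'(\be)=\bigcup_{j>l}s(\{\be,\al_j\})$. For each $i<l$, only finitely many $\al$ belong to $s'(\be)$ for all but countably many $\be\in J_i$, since otherwise some $s'(\be)$ would be infinite. Choose $\al_l\in J_l$ different from all these $\al$ and outside the sets $s(\{\al_j,\al_{j'}\})$ with $l<j<j'$. Then replace each $J_i$, $i<l$, by the uncountable set $\{\be\in J_i:\al_l\notin s'(\be)\}$.

In the end $\al_l\notin s(\{\al_i,\al_j\})$ whenever $i<j$ and $l\notin\{i,j\}$. This follows from the initial choice if $j<l$, from the shrinking if $i<l<j$, and from the choice of $\al_l$ if $l<i$.
\end{proof}

\subsection{Simplices of weight $\aleph_1$}
For a set $\Ga$ let $\De_\Ga=\{-1,1\}^\Ga$, and let $r_\al(\si)=\si(\al)$ be the coordinate functions. The next proposition is essentially known. Its parts (a) and (b) follow the arguments of H. Dobbertin \cite{Dob} and of \cite{GH}, respectively.

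\begin{proposition}\label{prop:aleph1}
Let $S$ be a Choquet simplex.
\begin{enumerate}
\item[(a)] For every family $(g_\al)_{\al<\om_1}$ in the unit ball of $\Aff(S)$ there is a positive unital operator $T:C(\De_{\om_1})\to\Aff(S)$ with $Tr_\al=g_\al$ for all $\al$.
\item[(b)] If $S$ has weight at most $\aleph_1$, then $\Aff(S)$ is isometric to a quotient of $C(\De_{\om_1})$, and $S$ is the trace simplex of a simple unital nuclear C*-algebra.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\mathcal B_\al$ be the algebra of clopen sets that depend only on the coordinates below $\al$. We define recursively a finitely additive map $\mu:\mathcal B_\al\to\Aff(S)_+$ with total mass $1$, taking unions at limit stages. For $\al<\om_1$, the algebra $\mathcal B_\al$ is the union of an increasing sequence of finite algebras. Applying the Riesz decomposition property to the atoms of each of them in turn, we get an additive map $\nu$ on $\mathcal B_\al$ with $0\le\nu\le\mu$ and total mass $(1+g_\al)/2$. For $B\in\mathcal B_\al$ put
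$$\mu(B\cap\{r_\al=1\})=\nu(B),\qquad\mu(B\cap\{r_\al=-1\})=\mu(B)-\nu(B).$$
This extends $\mu$ to $\mathcal B_{\al+1}$. Finally, let $T$ be integration with respect to $\mu$.

(b) The first assertion follows from (a), with $(g_\al)$ dense in the unit ball. For the second, let $G\ni1$ be a dense rational subspace of $\Aff(S)$ of size at most $\aleph_1$, with the strict ordering. It is a simple dimension group with state space $S$. Write it as the union of a continuous increasing chain of countable rational subspaces $G_\al\ni1$, $\al<\om_1$, with the interpolation property. By the theorems of Elliott and of Effros--Handelman--Shen (see \cite{Ef}), we can choose recursively simple unital AF algebras $A_\al$ with $K_0(A_\al)=G_\al$, and unital embeddings $A_\al\to A_{\al+1}$ inducing the inclusions. At limit stages we take inductive limits. The limit of all the $A_\al$ is simple and nuclear. Its trace simplex is the projective limit of the state spaces of the groups $G_\al$, which is $S$.
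\end{proof}

\section{The main results}

We write $\mathbb P(R)$ for the simplex of pseudo-rank functions of a unital von Neumann regular ring $R$.

\begin{theorem}\label{thm:simplex}
There is a Choquet simplex $K$ of weight $\aleph_2$ such that:
\begin{enumerate}
\item[(a)] No operator from a C*-algebra into $\Aff(K)$ has dense range.
\item[(b)] $K$ is not affinely homeomorphic to $\mathbb P(R)$ for any regular ring $R$.
\end{enumerate}
\end{theorem}

\begin{corollary}
$K$ is not affinely homeomorphic to a weak*-compact convex subset of the dual of a C*-algebra. In particular, it is not the simplex of tracial states of a C*-algebra, of KMS states of a flow, or of invariant probability measures of an action on a compact space.
\end{corollary}

\begin{proof}
Suppose that $K\con A^*$, and define $T:A\oplus\mathbb C\to\Aff(K)$ by $T(a,z)(y)=\operatorname{Re}(y(a)+z)$. The range of $T$ contains the constants and separates points, so it is dense by (S2). This contradicts (a).
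\end{proof}

\begin{theorem}\label{thm:predual}
There is an $L_1$-predual $X$ of density $\aleph_1$ such that no operator from a simplex space into $X$ has dense range. In particular, $X$ is not isomorphic to a quotient of a $C(L)$-space, of an $M$-space or of a simplex space.
\end{theorem}

The two cardinals are optimal, by Proposition \ref{prop:aleph1} and by \cite{JZ}, respectively. Both examples come from one construction, which has a \emph{signed} case and a \emph{positive} case. Fix an infinite cardinal $\ka$. Write $\De=\De_\ka$, and let $m$ be the Haar probability measure on $\De$.

\begin{definition}
For a compact space $\Om$, let $B(\Om)$ be the set of Radon measures on $\Om$ of norm at most $1$ in the signed case, and the set of Radon probability measures on $\Om$ in the positive case. A non-empty family $(\Ga_i,p_i)_i$, with $\Ga_i\con\ka$ and $p_i\in B(\De)$, is \emph{coherent} when $p_i$ and $p_j$ have the same marginal on $\De_s$ for all $i,j$ and all finite $s\con\Ga_i\cap\Ga_j$.
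\end{definition}

\begin{lemma}\label{lem:system}
In each of the two cases there are a Banach space $X$, finite dimensional subspaces $(E_s)_{s\in[\ka]^{<\om}}$, norm-one vectors $(f_\al)_{\al<\ka}$ and a linear contraction $g\mapsto\widehat g$ from $X$ into $C(\De)$ such that:
\begin{enumerate}
\item[(1)] $E_t\con E_s$ for $t\con s$, the union of the spaces $E_s$ is dense in $X$, and each $E_s$ is isometric to $\ell_\infty^{\dim E_s}$.
\item[(2)] $\widehat{f_\al}=r_\al$ for every $\al<\ka$.
\item[(3)] (Gluing property) For every coherent family $(\Ga_i,p_i)_i$ there is $y\in X^*$ with $\nrm y\le1$ such that
\begin{equation}\label{eq:glue}
\Big|y(g)-\int\widehat g\,dp_i\Big|\le2\dist(g,E_s)
\end{equation}
for all $g\in X$, all $i$ and all finite $s\con\Ga_i$.
\item[(4)] In the positive case $X=\Aff(K)$ for a Choquet simplex $K$. The functional $y$ in (3) can be taken to be the evaluation at a point of $K$, and $g\mapsto\widehat g(\si)$ is such an evaluation for every $\si\in\De$.
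\end{enumerate}
\end{lemma}

We first derive the theorems from this lemma, which is proved at the end of the paper. By (1) and (S4), $X$ is an $L_1$-predual of density at most $\ka$. By (2), $\nrm{f_\al-f_\be}=2$ for $\al\ne\be$, so the density is exactly $\ka$.

The proofs share some notation. Given an operator $T:Z\to X$ with $\nrm T\le1$, define a functional of norm at most $1$ on $C(\De,Z)$ by
$$\Phi(H)=\int_\De\widehat{T(H(\si))}(\si)\,dm(\si).$$
Suppose that $T$ has dense range and that $\ka$ is $\om_1$ or $\om_2$. Choose $z_\al\in Z$ with $\nrm{Tz_\al-f_\al}\le1/2$. By (2), $\Phi(r_\al z_\al)\ge1/2$, and $\ka$ many of the $z_\al$ have a common bound. After rescaling we obtain $c>0$, a set $I\con\ka$ of size $\ka$ and vectors $a_\al\in Z$ such that
\begin{equation}\label{eq:lift}
\nrm{a_\al}\le1\quad\text{and}\quad\Phi(r_\al a_\al)=\int r_\al\,\widehat{Ta_\al}\,dm\ge c\qquad(\al\in I).
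\end{equation}

For a finite set $u\con\ka$ and $\tau\in\De_u$, let $m_\tau$ be $m$ conditioned on $\si\rest u=\tau$. We say that $h\in C(\De,Z)$ \emph{depends on $u$} when $h(\si)$ is determined by $\tau=\si\rest u$, and we then write $h_\tau$ for this value. Functions that depend on a finite set are dense in $C(\De,Z)$. If $Z$ is a Banach algebra and $h$ depends on $u$, then for $\varphi\in C(\De)$ and $z\in Z$,
\begin{equation}\label{eq:split}
\Phi(\varphi hz)=2^{-|u|}\sum_{\tau\in\De_u}\int\varphi\,\widehat{T(h_\tau z)}\,dm_\tau.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:simplex} (a)]
Let $X=\Aff(K)$ be given by the positive case of Lemma \ref{lem:system} with $\ka=\om_2$. Suppose that $A$ is a C*-algebra and that $T:A\to X$ has dense range. We may assume that $\nrm T\le1$ and that \eqref{eq:lift} holds. Fix $\eps>0$.

Apply Lemma \ref{lem:polar} to $C(\De,A)$ with $\eps/2$, and perturb the resulting element. We obtain $h$ of norm at most $1$, depending on a finite set $u$, such that
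\begin{equation}\label{eq:positive}
\Phi(b)^2\le\Phi(hb^*b)+\eps\qquad(b\in C(\De,A),\ \nrm b\le1).
\end{equation}
For each pair $e=\{\al,\be\}\con I\setminus u$, choose a finite set $s(e)$ such that all the vectors $T(h_\tau a_\al^*a_\be)$ and $T(h_\tau a_\be^*a_\al)$, $\tau\in\De_u$, are within $\eps$ of $E_{s(e)}$. Let $N$ be a power of $2$. By Lemma \ref{lem:free} there is $F\con I\setminus u$ of size $N$ such that
$$s(e)\con\Ga_e:=(\ka\setminus F)\cup e\qquad(e\in[F]^2).$$

\begin{claim}\label{cl:bell}
For every $\tau\in\De_u$,
$$\sum_{\al,\be\in F,\ \al\ne\be}\ \int r_\al r_\be\,\widehat{T(h_\tau a_\al^*a_\be)}\,dm_\tau\le N^{3/2}+N+2\eps N^2.$$
\end{claim}

\begin{proof}[Proof of Claim]
Let $(w_{\al\be})_{\al,\be\in F}$ be a symmetric matrix of signs with operator norm $\sqrt N$, for instance the Walsh matrix. The row $(a_\al^*)_{\al\in F}$ and the column $(a_\be)_{\be\in F}$ have norm at most $\sqrt N$. Hence
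\begin{equation}\label{eq:walsh}
\Big\|\sum_{\al\ne\be}w_{\al\be}\,a_\al^*a_\be\Big\|\le N^{3/2}+N.
\end{equation}
For $e=\{\al,\be\}\in[F]^2$ consider the probability measures
$$p_e^\pm=(1\pm w_{\al\be}\,r_\al r_\be)\,m_\tau.$$
If $e'\ne e$, then $\Ga_e\cap\Ga_{e'}$ omits a point of $e$, and this point is not in $u$. So on finite subsets of $\Ga_e\cap\Ga_{e'}$ the measure $p_e^\pm$ has the same marginals as $m_\tau$. Therefore both $(\Ga_e,p_e^+)_e$ and $(\Ga_e,p_e^-)_e$ are coherent.

Let $y^+$ and $y^-$ be the corresponding glued functionals, and put $y=(y^+-y^-)/2$. Then $\nrm y\le1$, and \eqref{eq:glue} gives, for $\al\ne\be$ in $F$,
$$\int r_\al r_\be\,\widehat{T(h_\tau a_\al^*a_\be)}\,dm_\tau\le w_{\al\be}\,y\big(T(h_\tau a_\al^*a_\be)\big)+2\eps.$$
The claim follows by adding these inequalities and using \eqref{eq:walsh}.
\end{proof}

Let $b=\frac1N\sum_{\al\in F}r_\al a_\al$. Then $\nrm b\le1$, and $\Phi(b)\ge c$ by \eqref{eq:lift}. In the expansion of $\Phi(hb^*b)$, the terms with $\al=\be$ contribute at most $1/N$. The remaining terms are estimated by \eqref{eq:split} and Claim \ref{cl:bell}. Thus \eqref{eq:positive} yields
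$$c^2\le\frac1{\sqrt N}+\frac2N+3\eps.$$
This is false when $\eps$ is small and $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simplex} (b)]
We use the following facts from \cite[Chapters 2 and 17]{Go2}, in which all modules are finitely generated projective right $R$-modules. The submodules of $R^n$ are direct summands and form a modular lattice under sum and intersection. A summand of $M_1\oplus M_2$ is isomorphic to the direct sum of a summand of $M_1$ and a summand of $M_2$. Finally, $\mathbb P(R)$ can be identified with the set of non-negative additive functions $d$ on isomorphism classes of modules such that $d(R)=1$, with the pointwise topology.

Suppose that $K=\mathbb P(R)$, and define $[M]\in\Aff(K)$ by $[M](d)=d(M)$. By (S2), these functions span a dense subspace.

\begin{claim}\label{cl:dense}
Every $f\in\Aff(K)$ with $0\le f\le1$ is in the closure of the set $C=\{[M]/n:n\ge1,\ M\con R^n\}$.
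\end{claim}

\begin{proof}[Proof of Claim]
The set $C$ is closed under midpoints, so its closure is convex. Given $\varphi\in\Aff(K)^*$, let
$$\varphi^+(M)=\sup\{\varphi([M']):M'\text{ is a summand of }M\}.$$
This is finite, and it is additive by the property of summands recalled above. Both $\varphi^+$ and $M\mapsto\varphi^+(M)-\varphi([M])$ are non-negative, so they are non-negative multiples of points of $K$. As functionals on $\Aff(K)$, their difference is $\varphi$. Hence $\varphi(f)\le\varphi^+(R)\le\sup_C\varphi$, and the Hahn--Banach theorem applies.
\end{proof}

Let $\eps=1/20$. By Claim \ref{cl:dense} there are $n$, a set $I\con\om_2$ of size $\aleph_2$ and modules $M_\al\con R^n$, $\al\in I$, such that $\nrm{[M_\al]/n-(1+f_\al)/2}\le\eps$. Put
$$\rho_{\al\be}=\big([M_\al+M_\be]-[M_\al\cap M_\be]\big)/n.$$
Each $d\in K$ is a monotone valuation on the lattice of submodules of $R^n$. So $\rho_{\al\be}(d)$ is a pseudometric in $\al,\be$, bounded by $1$.

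Fix $\si\in\De$, and let $d\in K$ be the corresponding point given by (4). Then $d(M_\al)/n$ is within $\eps$ of $1$ if $\si(\al)=1$, and within $\eps$ of $0$ otherwise. It follows that $\rho_{\al\be}(d)\le2\eps$ if $\si(\al)=\si(\be)$, and that $\rho_{\al\be}(d)\ge1-2\eps$ otherwise. In other words,
\begin{equation}\label{eq:rho}
\nrm{\widehat{\rho_{\al\be}}-(1-r_\al r_\be)/2}\le2\eps.
\end{equation}
Choose finite sets $s(\{\al,\be\})$ with $\dist(\rho_{\al\be},E_{s(\{\al,\be\})})\le\eps$. Let $F=\{\al,\be,\gamma\}$ be given by Lemma \ref{lem:free}, and let $\Ga_e=(\ka\setminus F)\cup e$. Attach to the three sets $\Ga_e$ the measures
$$p_{\{\al,\be\}}=(1+r_\al r_\be)m,\quad p_{\{\be,\gamma\}}=(1+r_\be r_\gamma)m,\quad p_{\{\al,\gamma\}}=(1-r_\al r_\gamma)m.$$
As in Claim \ref{cl:bell}, this family is coherent. By (4), \eqref{eq:glue} and \eqref{eq:rho}, there is $d\in K$ with $\rho_{\al\be}(d)\le4\eps$, $\rho_{\be\gamma}(d)\le4\eps$ and $\rho_{\al\gamma}(d)\ge1-4\eps$. This contradicts the triangle inequality.
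\end{proof}

In the signed case more families are coherent, and one cardinal less is enough.

\begin{proof}[Proof of Theorem \ref{thm:predual}]
Let $X$ be given by the signed case of Lemma \ref{lem:system} with $\ka=\om_1$. Suppose that an operator from a simplex space into $X$ has dense range. Normalize it, and choose $c$, $I$ and $(a_\al)_{\al\in I}$ as in \eqref{eq:lift}. By Proposition \ref{prop:aleph1} (a), the vectors $a_\al$ are images of norm-one vectors under a contraction defined on a $C(L)$-space. After composing with it, we may assume that \eqref{eq:lift} holds for an operator $T:C(L)\to X$ with $\nrm T\le1$. We regard $\Phi$ as a Radon measure on $\De\times L$. Fix $\eps>0$.

\begin{claim}\label{cl:thin}
There are a finite set $u\con\ka$ and $h\in C(\De\times L)$, depending on $u$, such that $0\le h\le1$ and
\begin{enumerate}
\item[(i)] $2^{-|u|}\sum_{\tau\in\De_u}h_\tau\le\eps$ everywhere on $L$;
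\item[(ii)] $\Phi(r_\al ha_\al)\ge c-3\eps$ for every $\al\in I\setminus u$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
Let $\lambda$ be the marginal of $|\Phi|$ on $L$, and let $\nu$ be the Radon product of $m$ and $\lambda$. Consider the Lebesgue decomposition $\Phi=D\nu+\Phi'$, with $D\in L_1(\nu)$ and $\Phi'\perp\nu$. By regularity and Urysohn's lemma there is a continuous function $h_0$ with $0\le h_0\le1$ such that
$$\int(1-h_0)\,d|\Phi'|<\eps\quad\text{and}\quad\int h_0\,d\nu<\eps^2.$$
We may assume that $h_0$ depends on a finite set. For $\ell\in L$ put
$$\theta(\ell)=\int h_0(\si,\ell)\,dm(\si),\qquad h(\si,\ell)=\frac{\eps\,h_0(\si,\ell)}{\max\{\eps,\theta(\ell)\}}.$$
Then $\int h(\si,\ell)\,dm(\si)\le\eps$ for all $\ell$. This gives (i) for every finite $u$ on which $h$ depends.

The functions $h$ and $h_0$ agree outside $\De\times\{\theta>\eps\}$. The $|\Phi'|$-measure of this set is at most $\lambda(\{\theta>\eps\})\le\eps$. Hence $\int(1-h)\,d|\Phi'|\le2\eps$.

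Now choose a finite set $u$ and a continuous function $D_0$ such that both $h$ and $D_0$ depend on $u$ and $\nrm{(1-h)D-D_0}_{L_1(\nu)}\le\eps$. If $\al\notin u$, then $\int D_0\,r_\al a_\al\,d\nu=0$, as we see by integrating first in the coordinate $\al$. Therefore $|\Phi((1-h)r_\al a_\al)|\le3\eps$ for $\al\in I\setminus u$, and (ii) follows from \eqref{eq:lift}.
\end{proof}

Let $n=2^{|u|}$. For each $\al\in I\setminus u$, choose a finite set $s(\{\al\})$ such that all the vectors $T(h_\tau a_\al)$, $\tau\in\De_u$, are within $\eps$ of $E_{s(\{\al\})}$. By Lemma \ref{lem:free} there is $F\con I\setminus u$ of size $n$ with $s(\{\al\})\cap F\con\{\al\}$ for all $\al\in F$. Put
$$c(\tau,\al)=\int r_\al\,\widehat{T(h_\tau a_\al)}\,dm_\tau.$$
By \eqref{eq:split}, the average of $\sum_\tau c(\tau,\al_\tau)$ over all bijections $\tau\mapsto\al_\tau$ from $\De_u$ onto $F$ equals $\sum_{\al\in F}\Phi(r_\al ha_\al)$. So by (ii) we can fix a bijection with
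$$\sum_\tau c(\tau,\al_\tau)\ge n(c-3\eps).$$

Let $\Ga_\tau=(\ka\setminus F)\cup\{\al_\tau\}$ and $p_\tau=r_{\al_\tau}m_\tau$. Each $p_\tau$ has norm $1$. Two different sets $\Ga_\tau$ intersect in $\ka\setminus F$, and the marginals of every $p_\tau$ on finite subsets of $\ka\setminus F$ are zero. Thus the family $(\Ga_\tau,p_\tau)_\tau$ is coherent. Let $y$ be the glued functional. By \eqref{eq:glue} and (i),
$$n(c-3\eps)\le y\Big(T\sum_\tau h_\tau a_{\al_\tau}\Big)+2n\eps\le\Big\|\sum_\tau h_\tau\Big\|+2n\eps\le3n\eps.$$
Hence $c\le6\eps$. Since $\eps$ was arbitrary, this is a contradiction.
\end{proof}

We now construct the system.

\begin{proof}[Proof of Lemma \ref{lem:system}]
By recursion on $|s|$ we define finite sets $\Om_s\supseteq\De_s$ and linear maps $\pi_{t,s}:\ell_1(\Om_s)\to\ell_1(\Om_t)$, for $t\con s$, such that:
\begin{enumerate}
\item[(A)] $\pi_{t,s}$ maps $B(\Om_s)$ into $B(\Om_t)$.
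\item[(B)] $\pi_{s,s}$ is the identity, and $\pi_{q,t}\circ\pi_{t,s}=\pi_{q,s}$ for $q\con t\con s$.
\item[(C)] $\pi_{t,s}(\delta_\si)=\delta_{\si\rest t}$ for $\si\in\De_s$.
\end{enumerate}
Let $\mathcal D$ be a non-empty family of finite sets that is closed under taking subsets. We call $(x_t)_{t\in\mathcal D}$ \emph{compatible} when $x_t\in B(\Om_t)$ and $\pi_{q,t}x_t=x_q$ for all $q\con t\in\mathcal D$.

Let $\Om_\emptyset=\De_\emptyset$, a single point. For $s\ne\emptyset$, let $P_s$ be the set of compatible families $(x_t)_{t\subsetneq s}$. It is a polytope, and it is non-empty by (C). In the signed case it is the dual ball of the push-out of the spaces $\ell_\infty(\Om_t)$, $t\subsetneq s$. Let $V_s$ be the set of vertices of $P_s$, and let $\Om_s$ be the disjoint union of $\De_s$ and $V_s$. For $t\subsetneq s$, define $\pi_{t,s}$ by (C) on $\De_s$, and by
$$\pi_{t,s}(\delta_v)=v_t\qquad\text{for }v=(v_t)_{t\subsetneq s}\in V_s.$$
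Properties (A) and (B) need only be checked on point masses, where they are immediate.

\begin{claim}\label{cl:extend}
Every compatible family $(x_t)_{t\in\mathcal D}$ extends to a compatible family indexed by $[\ka]^{<\om}$.
\end{claim}

\begin{proof}[Proof of Claim]
We define $x_s$ for $s\notin\mathcal D$ by recursion on $|s|$. The family $(x_t)_{t\subsetneq s}$ belongs to $P_s$, so it is a convex combination $\sum_{v\in V_s}\lambda_vv$. Put $x_s=\sum_v\lambda_v\delta_v$. Then $x_s\in B(\Om_s)$ and $\pi_{t,s}x_s=x_t$ for all $t\subsetneq s$. No conflict arises with the given values, because $\mathcal D$ is closed under subsets.
\end{proof}

Taking for $\mathcal D$ the family of subsets of $t$, we see that $\pi_{t,s}$ maps $B(\Om_s)$ onto $B(\Om_t)$. Let $E_s=\ell_\infty(\Om_s)$. In both cases $\nrm g=\max\{|\langle x,g\rangle|:x\in B(\Om_s)\}$ for $g\in E_s$. Hence the adjoints $\pi_{t,s}^*:E_t\to E_s$ form a directed system of isometric embeddings. Let $X$ be the completion of its inductive limit. This gives (1).

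For $g\in E_s$ put $\widehat g(\si)=g(\si\rest s)$. By (C) this does not depend on $s$, so it extends to a linear contraction from $X$ into $C(\De)$. Let $f_\al\in E_{\{\al\}}$ be equal to $r_\al$ on $\De_{\{\al\}}$ and to $0$ on $V_{\{\al\}}$. This gives (2).

To prove (3), let $(\Ga_i,p_i)_i$ be coherent and put $\mathcal D=\bigcup_i[\Ga_i]^{<\om}$. For a finite set $s\con\Ga_i$, let $x_s$ be the marginal of $p_i$ on $\De_s$, regarded as a measure on $\Om_s$. By coherence $x_s$ does not depend on $i$, and by (C) the family $(x_s)_{s\in\mathcal D}$ is compatible. Extend it by Claim \ref{cl:extend}. The formula $y(g)=\langle x_s,g\rangle$, $g\in E_s$, then defines a functional on $X$ of norm at most $1$. If $s\con\Ga_i$ and $g\in E_s$, then $y(g)=\int\widehat g\,dp_i$. Both sides are $1$-Lipschitz functions of $g\in X$, so \eqref{eq:glue} follows.

Finally, in the positive case let $K$ be the set of all compatible families indexed by $[\ka]^{<\om}$. It is the projective limit of the finite dimensional simplices $B(\Om_s)$, and so it is a Choquet simplex by (S3). By Claim \ref{cl:extend}, $K$ projects onto each $B(\Om_s)$. Thus $\bigcup_sE_s$ is isometrically a subspace of $\Aff(K)$. It contains the constants and separates points, so $X=\Aff(K)$ by (S2). The functional $y$ constructed above is the evaluation at $(x_s)_s\in K$, and $g\mapsto\widehat g(\si)$ is the evaluation at $(\delta_{\si\rest s})_s\in K$. This gives (4).
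\end{proof}

\begin{thebibliography}{Dow}

\bibitem[Al]{Al} E. M. Alfsen, \emph{Compact convex sets and boundary integrals}, Springer, 1971.

\bibitem[Be]{Be} Y. Benyamini, \emph{An $M$-space which is not isomorphic to a $C(K)$ space}, Israel J. Math. 28 (1977), 98--102.

\bibitem[BL]{BL} Y. Benyamini and J. Lindenstrauss, \emph{A predual of $\ell_1$ which is not isomorphic to a $C(K)$ space}, Israel J. Math. 13 (1972), 246--254.

\bibitem[Bl]{Bl} B. Blackadar, \emph{Traces on simple AF C*-algebras}, J. Funct. Anal. 38 (1980), 156--168.

\bibitem[BP]{BP} J. Bourgain and G. Pisier, \emph{A construction of $\mathcal L_\infty$-spaces and related Banach spaces}, Bol. Soc. Brasil. Mat. 14 (1983), 109--123.

\bibitem[DV]{DV} E. B. Davies and G. F. Vincent-Smith, \emph{Tensor products, infinite products, and projective limits of Choquet simplexes}, Math. Scand. 22 (1968), 145--164.

\bibitem[Dob]{Dob} H. Dobbertin, \emph{Refinement monoids, Vaught monoids, and Boolean algebras}, Math. Ann. 265 (1983), 473--487.

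\bibitem[Dow]{Dow} T. Downarowicz, \emph{The Choquet simplex of invariant measures for minimal flows}, Israel J. Math. 74 (1991), 241--256.

\bibitem[Ef]{Ef} E. G. Effros, \emph{Dimensions and C*-algebras}, CBMS Regional Conference Series 46, Amer. Math. Soc., 1981.

\bibitem[Go1]{Go1} K. R. Goodearl, \emph{Algebraic representations of Choquet simplexes}, J. Pure Appl. Algebra 11 (1977), 111--130.

\bibitem[Go2]{Go2} K. R. Goodearl, \emph{Von Neumann regular rings}, second edition, Krieger, 1991.

\bibitem[GH]{GH} K. R. Goodearl and D. E. Handelman, \emph{Tensor products of dimension groups and $K_0$ of unit-regular rings}, Canad. J. Math. 38 (1986), 633--658.

\bibitem[HM]{HM} A. Hajnal and A. M\'at\'e, \emph{Set mappings, partitions, and chromatic numbers}, in: Logic Colloquium '73, North-Holland, 1975, 347--379.

\bibitem[JZ]{JZ} W. B. Johnson and M. Zippin, \emph{Separable $L_1$ preduals are quotients of $C(\Delta)$}, Israel J. Math. 16 (1973), 198--202.

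\bibitem[La]{La} H. E. Lacey, \emph{The isometric theory of classical Banach spaces}, Springer, 1974.

\bibitem[LL]{LL} A. J. Lazar and J. Lindenstrauss, \emph{Banach spaces whose duals are $L_1$ spaces and their representing matrices}, Acta Math. 126 (1971), 165--193.

\bibitem[LA]{LA} J. Lopez-Abad, \emph{A Bourgain--Pisier construction for general Banach spaces}, J. Funct. Anal. 265 (2013), 1423--1441.

\bibitem[Lu]{Lu} W. Lusky, \emph{Every separable $L_1$-predual is complemented in a C*-algebra}, Studia Math. 160 (2004), 103--116.

\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of operator algebras I}, Springer, 1979.

\bibitem[Vo]{Vo} N. N. Vorob'ev, \emph{Consistent families of measures and their extensions}, Theory Probab. Appl. 7 (1962), 147--163.

\bibitem[We1]{We1} F. Wehrung, \emph{Non-measurability properties of interpolation vector spaces}, Israel J. Math. 103 (1998), 177--206.

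\bibitem[We2]{We2} F. Wehrung, \emph{Lifting defects for nonstable $K_0$-theory of exchange rings and C*-algebras}, Algebr. Represent. Theory 16 (2013), 553--589.

\end{thebibliography}

\end{document}
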